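\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title{On irreducible graphs\\ and the $k$ disjoint paths problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{$k$ disjoint paths problem} asks for vertex-disjoint paths joining $k$ given pairs of vertices in an undirected graph. Humeau and Pous gave a simple $O(nm)$ algorithm for $k=2$. The best known bounds were $O(n+m)$ for $k=2$ and $(n+m)^{1+o(1)}$ for larger fixed $k$.

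We give a deterministic $O(n+m)$ algorithm for every fixed $k$. More generally, we find in linear time a subdivision of any fixed graph, some of whose branch vertices may be prescribed. Hence fixed minors, topological minors and immersions can be found in linear time, and every minor-closed class can be recognised in linear time.

The algorithm rests on a \emph{reduction theorem}: a piece of a graph which excludes a fixed minor can be replaced by an equivalent piece whose order is linear in that of its boundary. This lets us halve a graph, or find a large clique minor, by working only on pieces of constant size.
\end{abstract}

\section{Introduction}

\subsection{Disjoint paths problem}

Given distinct vertices $s_1,t_1,\dots,s_k,t_k$ in a graph with $n$ vertices and $m$ edges, the \emph{$k$ disjoint paths problem} asks for $k$ vertex-disjoint paths, the $i$th one joining $s_i$ to $t_i$.

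For $k=2$, the instances without a solution are described by the two paths theorem~\cite{Sey,Shi,Tho}. Humeau and Pous~\cite{HP} give a direct proof of its extension to tuples of any length, and derive from it a simple $O(nm)$ algorithm. Faster and more involved algorithms are known: a nearly linear one by Tholey~\cite{Tholey}, and a linear one by Kawarabayashi, Li and Reed~\cite{KLR}.

For fixed $k\ge3$, Robertson and Seymour~\cite{GM13} obtained $O(n^3)$. This was improved to $O(n^2)$ by Kawarabayashi, Kobayashi and Reed~\cite{KKR} (see~\cite{CGKTW} for the dependence on $k$), and to $(n+m)^{1+o(1)}$ by Korhonen, Pilipczuk and Stamoulis~\cite{KPS}. These algorithms also test for rooted minors. The authors of~\cite{KPS} observe that linear time seems to require different techniques. It has been reached for planar graphs~\cite{RRSS} and on fixed surfaces~\cite{GKST,COW}. We reach it on all graphs.

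\begin{theorem}\label{thm:paths}
For every fixed $k$, the $k$ disjoint paths problem can be solved, and the paths returned, in deterministic time $O(n+m)$.
\end{theorem}

We actually solve the following problem, where $H$ is a fixed graph.

\medskip
\noindent\textsc{Rooted Subdivision}\\
\textbf{Input:} A graph $G$, an injective partial map $\rho$ from $V(H)$ to $V(G)$, and a set $M\subseteq V(G)$.\\
\textbf{Output:} A subdivision of $H$ in $G$ in which the branch vertex of $i$ is $\rho(i)$ if this is defined and lies in $M$ otherwise, or the answer that there is none.

\begin{theorem}[Main theorem]\label{thm:main}
For every fixed $H$, \textsc{Rooted Subdivision} can be solved in deterministic time $O(n+m)$.
\end{theorem}

Theorem~\ref{thm:paths} is the case where $H$ is a matching and $\rho$ is total. The case where $\rho$ is empty and $M=V(G)$ is topological minor testing. For that problem, and for immersions, the best earlier bound we know of is $O(n^3)$, by Grohe, Kawarabayashi, Marx and Wollan~\cite{GKMW}.

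\begin{corollary}\label{cor:main}
The following can be done in time $O(n+m)$: finding a fixed graph as a minor, with a fixed number of roots; testing membership in a fixed minor-closed class; finding a fixed number of edge-disjoint paths between given pairs; and finding a (weak) immersion of a fixed graph.
\end{corollary}

These bounds are optimal in $n+m$. The hidden constants are enormous, however, and we give no analogue of the two paths theorem for $k\ge 3$. For $k=2$ the algorithm of~\cite{HP} remains far simpler.

\subsection{Reduction theorem}

Consider a graph $G$ which is attached to an unknown larger graph along a set $X$, its \emph{boundary}. Fix $d$. Roughly, $G$ is \emph{$d$-irreducible} if every deletion, and every contraction away from $X$, destroys some subdivision of a graph with at most $d$ vertices in some such larger graph. The precise definition is in Section~\ref{sec:defs}.

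\begin{theorem}[Reduction theorem]\label{thm:reduction}
For all $d$ and $t$ there is a constant $c$ such that every $d$-irreducible boundaried graph $(G,X)$ without a $K_t$ minor has at most $c(|X|+1)$ vertices.
\end{theorem}

Baste, Sau and Thilikos~\cite{BST} proved such a linear bound for the smallest graph that behaves like $G$ with respect to unrooted minors, and used it for dynamic programming. Theorem~\ref{thm:reduction} is the version of their result that we need: it covers rooted subdivisions, and the small graph is a minor of the original one, so that solutions can be pulled back. Our proof follows their general plan, but replaces homogeneous walls by a counting argument.

The point of this paper is that such a bound gives a linear-time algorithm. A graph without a $K_t$ minor can be cut into pieces of constant size whose boundaries have total size about $\varepsilon n$. Replacing each piece by an irreducible one, found by exhaustive search, halves the graph. Thus we never search for a wall or an irrelevant vertex; these only occur in the proof of Theorem~\ref{thm:reduction}. When the process fails it returns a large clique minor, which we exploit within the bags of a tree decomposition computed by Korhonen's algorithm~\cite{Kor}.

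Repeatedly shrinking a graph by a constant factor is the scheme of Bodlaender~\cite{Bod} and of~\cite{KLR}. Separating the minor-free case from the highly connected case with a clique minor is the scheme of~\cite{GKMW,KPS}.

\subsection{Contributions}

We contribute:
\begin{itemize}
\item a linear bound on irreducible graphs that exclude a minor (Section~\ref{sec:theorem});
\item a linear-time procedure which reduces a graph to constant size or finds a clique minor (Section~\ref{ssec:shrink});
\item linear-time algorithms for disjoint paths and rooted subdivisions in all graphs (Sections~\ref{ssec:linkages} to~\ref{ssec:extract}).
\end{itemize}

\subsection{Outline}

Section~\ref{sec:defs} contains the definitions and the six known theorems on which we rely. Section~\ref{sec:reducts} treats graphs with a boundary of bounded size. Section~\ref{sec:theorem} proves the reduction theorem. Section~\ref{sec:algorithm} presents the algorithm; from Section~\ref{sec:theorem} it only uses the statement of Theorem~\ref{thm:reduction}.

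\section{Definitions}\label{sec:defs}

\subsection{Standard notations and terminology}

Graphs are finite, simple and undirected. The \emph{order} of a graph is its number of vertices, and $[d]=\{1,\dots,d\}$. For a set $Y$ of vertices, $N(Y)$ is the set of vertices outside $Y$ with a neighbour in $Y$. A \emph{separation} of $G$ is a pair $(A,B)$ with $A\cup B=V(G)$ and no edge between $A\setminus B$ and $B\setminus A$; its \emph{order} is $|A\cap B|$.

A \emph{linkage} is a set of vertex-disjoint paths, where single vertices count as paths. Two linkages are \emph{equivalent} if their paths have the same pairs of ends. A \emph{$K_t$-model} consists of $t$ disjoint, connected, pairwise adjacent sets of vertices, its \emph{branch sets}. A cycle of a plane graph \emph{surrounds} a vertex, or an edge, if that vertex, or the interior of that edge, lies in the open disc bounded by the cycle.

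\emph{Bounded} always means bounded by a function of the parameters fixed in the current statement, and the same convention applies to \emph{linear time}. We use the word RAM and adjacency lists.

\subsection{Labelled graphs and reducts}

A graph is \emph{$d$-labelled} if every vertex carries a subset of $[d]$, its \emph{list}. A \emph{$d$-pattern} is a graph $H$ with $V(H)\subseteq[d]$. An \emph{$H$-subdivision} in a labelled graph is a subdivision of $H$ in which the branch vertex $\varphi(i)$ of each $i\in V(H)$ has $i$ in its list.

A \emph{boundaried graph} $(G,X)$ is a labelled graph with a set $X\subseteq V(G)$. A \emph{context} for it is a labelled graph $F$ with $V(F)\cap V(G)=X$, whose lists agree with those of $G$ on $X$. A \emph{piece} of $(G,X)$ is a boundaried graph $(G_1,X_1)$ such that $G=G_1\cup G_2$ for some $G_2$ sharing no edge with $G_1$, and $V(G_1)\cap(V(G_2)\cup X)\subseteq X_1$.

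\begin{definition}
A \emph{reduct} of $(G,X)$ is a graph obtained from $G$ by a sequence of the following operations: deleting an edge; deleting a vertex outside $X$; emptying the list of a vertex outside $X$; contracting an edge whose ends are outside $X$ and have empty lists. A reduct $G'$ is
\begin{itemize}
\item \emph{$d$-faithful} if, for every $d$-labelled context $F$ and every $d$-pattern $H$ such that $G\cup F$ has an $H$-subdivision, $G'\cup F$ has one too;
\item \emph{linkage-faithful} if every linkage of $G$ with ends in $X$ has an equivalent linkage in $G'$.
\end{itemize}
A $d$-labelled $(G,X)$ is \emph{$d$-irreducible} if its only $d$-faithful reduct is $G$ itself.
\end{definition}

A contracted vertex has an empty list, so it is never a branch vertex. Hence every $H$-subdivision in $G'\cup F$ \emph{lifts} to one in $G\cup F$, by expanding contracted vertices into paths.

\subsection{Known results}

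A tuple $T$ of distinct vertices is \emph{crossless} if there are no two disjoint paths, internally disjoint from $T$, whose four ends lie in $T$ and alternate in its cyclic order. A \emph{rib with frame $T$} is a plane graph whose outer face is bounded by the cycle $T$ and whose inner faces are exactly its triangles. A \emph{web} is obtained from a rib by adding, for each triangle, a possibly empty clique joined completely to that triangle.

\begin{theorem}[Generalised two paths theorem~\cite{HP}, see also~\cite{GM9,KTW}]\label{thm:web}
If a tuple $T$ of at least four vertices is crossless in $G$, then $G$ is a spanning subgraph of a web with frame $T$.
\end{theorem}

Take the grid with $r$ rows and $2r$ columns, delete every other vertical edge so as to obtain a hexagonal grid, and delete the two vertices of degree one. An \emph{$r$-wall} is a subdivision of this graph. Its \emph{pegs} are the vertices which had degree two before subdividing.

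\begin{theorem}[Walls~\cite{DH} and flat walls~\cite{KTW}]\label{thm:flat}
For every $t$ there is an integer $a$ such that the following holds for all $r\ge4$. Every graph $G$ of treewidth at least $ar$ without a $K_t$ minor has a set $A$ of at most $a$ vertices, an $r$-wall $W$ in $G-A$, and a separation $(V_0,V_1)$ of $G-A$ such that:
\begin{itemize}
\item $V(W)\subseteq V_1$;
\item $T=V_0\cap V_1$ lies on the outer cycle of $W$ and contains the pegs of $W$;
\item $T$, ordered along that cycle, is crossless in $G[V_1]$.
\end{itemize}
\end{theorem}

Here~\cite{DH} provides a wall of height linear in the treewidth, and~\cite{KTW} a flat subwall of linear height. Flatness in the sense of~\cite{KTW} implies the last item.

\begin{theorem}[Irrelevant vertex theorem~\cite{GM22}]\label{thm:irr}
For every $\ell$ there is $h\ge1$ with the following property. Let $J=J_1\cup J_2$, with $J_1$ drawn in the plane. Let $x$ be a vertex or an edge of $J_1$ surrounded by $h$ disjoint cycles of $J_1$, none of which surrounds a vertex of $J_1\cap J_2$. Then every linkage of $J$ with at most $\ell$ paths and with ends in $J_2$ has an equivalent linkage in $J-x$.
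\end{theorem}

The case of an edge follows from that of a vertex by subdividing it.

\begin{theorem}[\cite{GM20,GM23}]\label{thm:wqo}
Let $Z$ be a set of vertices of $G$. Then $G$ has a minor of order bounded in terms of $|Z|$, in which the vertices of $Z$ are neither deleted nor merged with each other, and in which every linkage of $G$ with ends in $Z$ has an equivalent linkage.
\end{theorem}

Indeed, graphs with $|Z|$ roots are well-quasi-ordered by rooted minors, and there are finitely many equivalence classes of linkages with ends in $Z$. So only finitely many rooted graphs are minimal subject to realising a given set of classes.

\begin{theorem}[\cite{RW}]\label{thm:dense}
For every $t$ there is $\alpha$ such that a $K_t$-model can be found in linear time in every non-empty graph of minimum degree at least $\alpha$.
\end{theorem}

\begin{theorem}[Lean tree decompositions~\cite{Kor}]\label{thm:lean}
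For every fixed $k$, one can compute in deterministic linear time a tree decomposition of a given graph in which adjacent bags share fewer than $k$ vertices, and any two $k$-subsets of the same bag are joined by $k$ disjoint paths of the graph.
\end{theorem}

\section{Reducts and small boundaries}\label{sec:reducts}

\subsection{Replacing pieces}

\begin{proposition}\label{prop:basic}
Let $(G,X)$ be $d$-labelled.
\begin{enumerate}
\item Both notions of faithfulness are transitive.
\item Replacing a piece by a $d$-faithful (resp.\ linkage-faithful) reduct of it gives a $d$-faithful (resp.\ linkage-faithful) reduct of $(G,X)$. In particular, pieces of $d$-irreducible graphs are $d$-irreducible.
\item If $|X|\le b$, then every $(d+2b)$-faithful reduct is $d$-faithful and linkage-faithful.
\end{enumerate}
\end{proposition}
\begin{proof}
The first item is immediate. For the second, the rest of $G$ together with a context for $(G,X)$ forms a context for the piece $(G_1,X_1)$. Likewise, a linkage with ends in $X$ meets $G_1$ in a linkage with ends in $X_1$, which may be exchanged for any equivalent one.

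For the third, take a linkage with ends in $X$. Attach a new pendant vertex to each end, or two if the path is a single vertex, and give the new vertices private labels from $[d+2b]\setminus[d]$. In this context, the subdivisions of a suitable matching correspond to the equivalent linkages.
\end{proof}

\subsection{Small contexts}

Call a $d$-labelled context \emph{small} if it has at most $2|X|+d+d^2$ vertices.

\begin{lemma}\label{lem:small}
For all $b,d$ there are $z(b,d)$ and $s(b,d)$ such that the following hold for every $d$-labelled $(G,X)$ with $|X|\le b$.
\begin{enumerate}
\item To check that a reduct is $d$-faithful, it suffices to consider small contexts.
\item There is a set $Z$ of at most $z(b,d)$ vertices of $G$ with the following property. For all $F$ and $H$, if $G\cup F$ has an $H$-subdivision, then it has one in which $Z$ contains every vertex of $G$ that is a branch vertex, or is adjacent in the subdivision to a branch vertex or to a vertex of $X$.
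\item $(G,X)$ has a $d$-faithful reduct of order at most $s(b,d)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Sigma$ be an $H$-subdivision in $G\cup F$. Delete from $F$ the edges, and the vertices outside $X$, which $\Sigma$ does not use. The remaining vertices of $F-X$ which are not branch vertices form at most $d^2+|X|$ paths. Empty their lists and contract each path to a vertex. The resulting context $F_0$ is small, and $G\cup F_0$ has an $H$-subdivision. Moreover $F_0$ is a reduct of $(F,X)$. So for any reduct $G'$ of $G$, a subdivision in $G'\cup F_0$ lifts to $G'\cup F$ without changing its part in $G'$. This proves the first item.

Up to isomorphism fixing $X$, there are boundedly many pairs formed of a small context $F_0$ and a $d$-pattern $H$. For each pair, fix an $H$-subdivision in $G\cup F_0$ if there is one. Let $Z_0$ consist of $X$ and of the branch vertices in $G$ of the fixed subdivisions. Let $Z_1$ be the set of vertices of $G-Z_0$ adjacent to $Z_0$ in some fixed subdivision. The set $Z=Z_0\cup Z_1$ has bounded size, and the second item follows by lifting the fixed subdivisions.

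Each fixed subdivision meets $G-Z_0$ in a linkage with ends in $Z_1$. Empty all lists outside $Z_0$, and perform on $G-Z_0$ the deletions and contractions given by Theorem~\ref{thm:wqo} for $Z_1$. This gives a reduct of bounded order in which each fixed subdivision has a counterpart. It is $d$-faithful by the first item.
\end{proof}

Thus a $d$-irreducible graph with $|X|\le b$ has order at most $s(b,d)$. Also, by the first item, a $d$-irreducible $d$-faithful reduct of a graph of bounded order can be computed in constant time.

\section{Reduction theorem}\label{sec:theorem}

We show that the treewidth of an irreducible graph is $O(\sqrt{|X|+1})$, and conclude by divide and conquer.

\subsection{Annuli}

Our first lemma confines a linkage to a few crossing points of an annulus. It plays the role of the combing lemma of~\cite{GST}.

\begin{lemma}\label{lem:annulus}
Let $\Gamma$ be a graph drawn in a closed annulus $\Omega$ of the plane. Let $C_1,\dots,C_{2h}$ be disjoint nested cycles of $\Gamma$, with $C_1$ and $C_{2h}$ bounding $\Omega$. One can delete edges one at a time, each of them surrounded by $h$ disjoint cycles of the current graph that bound discs in $\Omega$, until a set of at most $2h$ vertices meets all $C_1$-$C_{2h}$ paths.
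\end{lemma}
\begin{proof}
We never delete an edge of the cycles $C_j$. If there is no such set, then Menger's theorem gives disjoint $C_1$-$C_{2h}$ paths $P_{-h},\dots,P_h$, which we number in cyclic order. Let $e$ be an edge of $P_0$ whose interior lies strictly between $C_h$ and $C_{h+1}$.

For $j\in[h]$, let $\Omega_j$ be the closed annulus between $C_{h+1-j}$ and $C_{h+j}$. Let $\Theta_j$ be the closed disc cut out of $\Omega$ by $P_{-j}$ and $P_j$ which contains $P_0$. Put $T_j=C_{h+1-j}\cup C_{h+j}\cup P_{-j}\cup P_j$. The face of $T_j$ containing the interior of $e$ is included in $\Omega_j\cap\Theta_j$. It is a bounded face, so its boundary contains a cycle $C'_j$ surrounding $e$. This cycle lies in $\Theta_j$, and hence bounds a disc in $\Omega$. For $j<j'$, the set $\Omega_j\cap\Theta_j$ is disjoint from $T_{j'}$, so $C'_j$ and $C'_{j'}$ are disjoint. We may thus delete $e$ and continue.
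\end{proof}

\subsection{Irrelevant vertices}

\begin{lemma}\label{lem:treewidth}
For all $d,t$ there is $c_1$ with the following property. If a $d$-labelled $(G,X)$ has no $K_t$ minor and has treewidth at least $c_1\sqrt{|X|+1}$, then $G-v$ is a $d$-faithful reduct for some $v\notin X$.
\end{lemma}
\begin{proof}
Take $a$ from Theorem~\ref{thm:flat} and put $\ell=a+d+d^2$. Take $h$ from Theorem~\ref{thm:irr} for this $\ell$, and put $p=2\ell+1$ and $z=z(a+2h,d)$. None of these depends on $X$. Apply Theorem~\ref{thm:flat} with $r$ a large constant times $\sqrt{|X|+1}$, and let $A,W,V_0,V_1,T$ be as there.

\step{1. A plane graph of large treewidth.}
By Theorem~\ref{thm:web}, $G[V_1]$ is a spanning subgraph of a web with frame $T$. Let $U$ be the vertex set of its rib, and call the components of $G[V_1]-U$ \emph{flaps}. The neighbourhood in $G-A$ of a flap is contained in a triangle of the rib. For each set $Y$ which is the neighbourhood of some flap, add to $G[U]$ one new vertex $u_Y$ adjacent to $Y$. The resulting graph $\Gamma$ is planar: draw $u_Y$ in the face $Y$ of the rib if $|Y|=3$, and next to $Y$ otherwise. All vertices of $T$ are incident with one face $f_0$ of $\Gamma$.

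Let $\pi$ send the vertices of each flap with neighbourhood $Y$ to $u_Y$, and fix the vertices of $\Gamma$; it is undefined elsewhere. It maps connected subsets of $V_1$ to connected sets. A path with ends in $U$ which meets a flap with neighbourhood $Y$ contains two vertices of $Y$. As $|Y|\le3$, disjoint such paths have disjoint images.

The wall $W$ contains $r-2$ disjoint horizontal paths and $r-2$ disjoint vertical paths, all with pegs as ends, such that each horizontal path meets each vertical one. Their images have the same intersection pattern, so the unions of a horizontal and a vertical image form a bramble of order at least $r-2$. Hence $\Gamma$ has treewidth at least $r-3$. Being planar, it contains a wall of height $\Omega(r)$.

\step{2. Zones.}
View $\Gamma$ on the sphere. By the choice of $r$, this wall contains $|X|+2$ subwalls of any required constant height which bound pairwise disjoint discs. The interior $\Delta$ of one of these discs avoids $\pi(X)$ and $f_0$, and therefore avoids $T$. Put the point at infinity outside $\Delta$. Inside $\Delta$ we find:
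\begin{itemize}
\item $p$ disjoint nested closed annuli $\Omega_1,\dots,\Omega_p$, each with $2h$ cycles of $\Gamma$ as in Lemma~\ref{lem:annulus};
\item inside the innermost annulus's hole, $pz+1$ disjoint closed discs, each bounded by the outermost of $h$ disjoint cycles of $\Gamma$ surrounding a vertex of $U$, its \emph{centre}.
\end{itemize}
Call these annuli and discs \emph{zones}. For a zone $\Omega$, let $\Gamma_\Omega$ be the part of $\Gamma$ drawn in $\Omega$, and define a reduct $G^\Omega$ of $(G,X)$ as follows. For each $u_Y\in\Omega$, choose one flap with neighbourhood $Y$, empty its lists and contract it to $u_Y$. Delete the other flaps with neighbourhood $Y$, and the edges between $u_Y$ and $A$. None of these flaps meets $X$. The graph $\Gamma_\Omega$ is a subgraph of $G^\Omega-A$, and for every context $F$:
\begin{equation}\label{eq:flat}
\text{every edge of $(G^\Omega\cup F)-A$ at a vertex in the interior of $\Omega$ belongs to $\Gamma_\Omega$.}
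\end{equation}

\step{3. Special vertices.}
Let $\Sigma$ be an $H$-subdivision in $G\cup F$ or $G^\Omega\cup F$. Deleting from $\Sigma$ the vertices of $A$ and the edges at branch vertices leaves a linkage $L(\Sigma)$ with at most $\ell$ paths. Call its ends \emph{special}. They are the vertices outside $A$ which are branch vertices, or are adjacent in $\Sigma$ to a branch vertex or to a vertex of $A$. Exchanging $L(\Sigma)$ for an equivalent linkage avoiding $A$ gives an $H$-subdivision with the same special vertices.

Say that $\Sigma$ \emph{spares} a zone if $\pi$ maps no special vertex into it. We use three facts.
\begin{enumerate}
\item[(a)] Lifting from $G^\Omega\cup F$ to $G\cup F$ does not change which zones are spared, since it expands $u_Y$ within $\pi^{-1}(u_Y)$.
\item[(b)] If $\Sigma\subseteq G\cup F$ spares $\Omega$, then $G^\Omega\cup F$ has an $H$-subdivision with the same special vertices. Indeed, the modified flaps contain no special vertex. Apply $\pi$ to their vertices in $L(\Sigma)$ and shorten the resulting walks to paths. As above, no $u_Y$ is used by two paths.
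\item[(c)] Suppose that $\Sigma\subseteq(G^\Omega-E)\cup F$ spares $\Omega$, where $E\subseteq E(\Gamma_\Omega)$. Let $x$ be a vertex or an edge surrounded by $h$ disjoint cycles of $\Gamma_\Omega-E$ that bound discs in $\Omega$. Then $\Sigma$ can be changed within $(G^\Omega-E)\cup F$ so as to avoid $x$, keeping its special vertices. This is Theorem~\ref{thm:irr} for $L(\Sigma)$, with $J_1=\Gamma_\Omega-E$; it applies by~\eqref{eq:flat}.
\end{enumerate}

\step{4. Each annulus gives a small boundary.}
Let $E_i$ and $S_i$ be the deleted edges and the separating set given by Lemma~\ref{lem:annulus} for $\Gamma_{\Omega_i}$, and put $G_i=G^{\Omega_i}-E_i$. Let $I_i$ be the set of vertices of $G_i$ which $\pi$ maps into the open hole of $\Omega_i$.

Consider a path of $G_i-A$ from $I_i$ to $X$. Its image is a walk in $\Gamma-E_i$ until the path reaches $T$ or $X$, which happens outside $\Delta$. So this walk crosses $\Omega_i$ and meets $S_i$, and then so does the path.

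Let $B_i$ consist of $S_i\cup A$ and of the components of $G_i-(S_i\cup A)$ which meet $I_i$. We have just shown that $(G_i[B_i],S_i\cup A)$ is a piece of $(G_i,X)$. Its boundary has at most $a+2h$ vertices. Let $Z_i$ be the set given for it by Lemma~\ref{lem:small}(2). The sets $Z_i$ have at most $pz$ vertices in total, so some disc zone $D$ avoids every $\pi(Z_i)$. Let $v$ be its centre.

\step{5. The vertex $v$ is irrelevant.}
Let $\Sigma$ be an $H$-subdivision in $G\cup F$. It has at most $2\ell$ special vertices, so it spares some $\Omega_i$. By (b), and by (c) applied to each edge of $E_i$ in turn, $G_i\cup F$ has an $H$-subdivision. By the choice of $Z_i$, it has one whose special vertices in $B_i$ all belong to $Z_i$. This one spares $D$, because the vertices mapped into $D$ belong to $I_i\subseteq B_i$.

Lift it to $G\cup F$; by (a) it still spares $D$. By (b) and (c), $G^D\cup F$ has an $H$-subdivision avoiding $v$. Its lift lies in $(G-v)\cup F$.
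\end{proof}

\subsection{Counting vertices}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Write $b=|X|$. By Lemma~\ref{lem:treewidth} there is an integer $c_2\ge1$ such that, for $b\ge1$, the treewidth of $G$ is at most $c_2\sqrt b-1$. Put $\gamma=14c_2$ and $s=s(12\gamma^2,d)$. If $b\le12\gamma^2$, then $G$ has order at most $s$. It thus suffices to prove, by induction on $b\ge4\gamma^2$, that
\[
|V(G)|\le 2s\,(b-\gamma\sqrt b).
\]
This holds for $b\le12\gamma^2$, since $b-\gamma\sqrt b\ge b/2$.

For larger $b$, the treewidth bound gives a separation $(A,B)$ of order at most $c_2\sqrt b<b/3$ with $|X\setminus A|,|X\setminus B|\le2b/3$. The graphs $G[A]$ and $G[B]$, with boundaries $(X\cap A)\cup(A\cap B)$ and $(X\cap B)\cup(A\cap B)$, are pieces. So they are $d$-irreducible. Their boundary sizes $b_1,b_2$ satisfy $b/3\le b_i<b$ and $b_1+b_2\le b+2c_2\sqrt b$. By induction,
\[
|V(G)|\le 2s\Bigl(b+\frac{\gamma}{7}\sqrt b-2\gamma\sqrt{b/3}\Bigr)\le 2s\,(b-\gamma\sqrt b),
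\]
as $2/\sqrt3-1/7>1$.
\end{proof}

\section{Disjoint paths problem}\label{sec:algorithm}

\subsection{Method}

Call a boundaried graph \emph{uniform} if all non-empty lists outside its boundary are equal. Pieces and reducts of uniform graphs are uniform. Once $d$ is fixed, we call a reduct \emph{faithful} if it is both $d$-faithful and linkage-faithful. Our goal is the following.

\begin{theorem}\label{thm:kernel}
Fix $b$ and $d$. Given a uniform $d$-labelled $(G,X)$ with $|X|\le b$, one can compute a faithful reduct of bounded order in linear time.
\end{theorem}

We first show how to compute such a reduct or a large clique minor (Section~\ref{ssec:shrink}). We then show that it is enough to treat graphs which cannot be split into two large parts by few vertices (Section~\ref{ssec:unbreakable}). In those graphs a clique minor makes routing easy. We use this first for $d=0$, which already gives Theorem~\ref{thm:paths} (Section~\ref{ssec:linkages}), and then for all $d$ (Section~\ref{ssec:subdivisions}).

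Reducts are stored as follows. Each edge remembers one edge of the input graph from which it stems, and we keep the list of contracted edges. These edges form a spanning tree of the set merged into each vertex. So subdivisions and models can be lifted in linear time, however many successive reducts were taken.

\subsection{Shrinking or finding a clique minor}\label{ssec:shrink}

\begin{lemma}\label{lem:division}
For every $t$ there is $c_3$ such that the following can be done in linear time, for each fixed $\varepsilon>0$. Given $(G,X)$, return either a $K_t$-model, or a set $S\supseteq X$ and a partition of $V(G)\setminus S$ into sets $V_i$ of bounded size, with neighbourhoods $N(V_i)\subseteq S$ of bounded size, such that
\[
|S|+\sum_i\bigl(|N(V_i)|+1\bigr)\le\varepsilon n+c_3(|X|+1).
\]
\end{lemma}
\begin{proof}
Take $\alpha$ from Theorem~\ref{thm:dense}. We shall build a bounded number of minors of $G$, starting with $G$ itself. In each of them we repeatedly remove a vertex of degree less than $\alpha$. If this gets stuck, we return a $K_t$-model by Theorem~\ref{thm:dense}. So we may assume that each of these minors has an ordering in which every vertex has fewer than $\alpha$ later neighbours. Such a graph with $\nu$ vertices has at most $\alpha\nu$ edges and at most $2^\alpha\nu+1$ cliques, each of size at most $\alpha$. Let $\eta>0$ be a small constant.

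Let $S_0$ be the set of vertices of degree more than $2\alpha/\eta$, so that $|S_0|\le\eta n$. We partition $G-S_0$ into connected \emph{clusters} by the star contraction of~\cite{CHW}, starting from single vertices. Contract the clusters, weight each edge by the number of edges it represents, and let $w$ be the total weight. Each cluster with a later neighbour selects its heaviest edge to such a neighbour, which becomes its parent. The selected edges form a forest of weight at least $w/\alpha$. Splitting them by the parity of their depth gives two forests of stars, and we merge the stars of the heavier one. This multiplies $w$ by at most $1-1/(2\alpha)$. After boundedly many rounds we have $w\le\eta n$. The clusters have bounded size, since $G-S_0$ has bounded degree.

Let $S$ consist of $X$, $S_0$ and the ends of the edges between clusters, so that $|S|\le|X|+3\eta n$. The components of $G-S$ have bounded size and bounded neighbourhoods.

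We now build a minor $G^*$ with vertex set $S$, initially without edges. Consider the components $C$ of $G-S$ in turn. If two vertices of $N(C)$ are not yet adjacent in $G^*$, add an edge between them and call $C$ \emph{used}. Adjacency tests take constant time once all pairs contained in some $N(C)$ have been numbered by radix sort.

There are at most $\alpha|S|$ used components. Contracting them gives a minor with at most $(\alpha+1)|S|$ vertices, so the sizes of their neighbourhoods add up to at most $\alpha(\alpha+1)|S|$. Each used component becomes one set $V_i$.

The neighbourhood of an unused component is a clique of $G^*$. Sort these components by neighbourhood, and cut each class into groups of $\lceil1/\eta\rceil$ components and at most one smaller group. Each group becomes one set $V_i$. There are at most $\eta n+2^\alpha|S|+1$ groups, each with at most $\alpha$ neighbours.

Altogether, the sum in the statement is at most $c_3(\eta n+|X|+1)$, where $c_3$ depends only on $t$. Take $\eta=\varepsilon/c_3$.
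\end{proof}

\begin{proposition}\label{prop:shrink}
Fix $b,d,t$. Given a $d$-labelled $(G,X)$ with $|X|\le b$, one can compute in linear time either a $K_t$-model in $G$ or a $d$-faithful reduct of bounded order.
\end{proposition}
\begin{proof}
Take $c\ge1$ from Theorem~\ref{thm:reduction} and run Algorithm~\ref{algo:shrink}. The pieces have bounded order, so each is handled in constant time. The replacements are $d$-faithful by Proposition~\ref{prop:basic}. By Theorem~\ref{thm:reduction}, one iteration turns a graph of order $n$ into one of order at most
\[
|S|+c\sum_i\bigl(|N(V_i)|+1\bigr)\le n/4+cc_3(b+1)\le n/2 .
\]
The new graph has at most $\alpha n$ edges. So the running times of the iterations form a geometric series.
\end{proof}

\begin{algorithm}[ht]
\caption{Shrinking a graph or finding a clique minor.}\label{algo:shrink}
\begin{algorithmic}[1]
\Procedure{Shrink}{$G,X$}
\While{$|V(G)|>4cc_3(b+1)$}
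\State apply Lemma~\ref{lem:division} with $\varepsilon=1/(4c)$
\If{it finds a $K_t$-model} \Return its lift \EndIf
\For{each set $V_i$}
\State $G_i\gets$ the piece formed by $V_i$ and its incident edges, with boundary $N(V_i)$
\If{$G_i$ has a $K_t$-model} \Return its lift \EndIf
\State replace $G_i$ by a $d$-irreducible $d$-faithful reduct
\EndFor
\EndWhile
\State \Return $G$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{Unbreakable graphs}\label{ssec:unbreakable}

We say that $(G,X)$ is \emph{$(q,k)$-unbreakable} if $|X|<k$ and every separation $(A,B)$ of order less than $k$ with $X\subseteq A$ satisfies $\min(|A|,|B|)\le q$.

\begin{lemma}\label{lem:unbreakable}
For all $d,k$ there is $q$ with the following property. If faithful reducts of bounded order can be computed in linear time for $(q,k)$-unbreakable uniform $d$-labelled graphs, then this can be done for all uniform $d$-labelled $(G,X)$ with $|X|<k$.
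\end{lemma}
\begin{proof}
Put $s=s(k,d+2k)$ and $q=k+(k+2^k)s$. By Lemma~\ref{lem:small} and Proposition~\ref{prop:basic}(3), a graph of bounded order with fewer than $k$ boundary vertices can be replaced, in constant time, by a faithful reduct of order at most $s$. We call this \emph{minimising}.

Let $G^+$ be $G$ with $X$ made into a clique. Apply Theorem~\ref{thm:lean} to $G^+$, and root the tree at a bag containing $X$. For a node $u$, let $\beta_u$ be its bag, and let $X_u$ be the intersection of $\beta_u$ with the parent's bag; at the root, let $X_u=X$. Assign each edge of $G$ to the highest node whose bag contains both its ends. Let $G_u$ consist of the vertices and edges of the subtree at $u$. Then $(G_u,X_u)$ is a piece of $(G,X)$.

We compute, bottom-up, a faithful reduct of each $(G_u,X_u)$ of order at most $s$. At a node $u$, let $G'$ be the union of $\beta_u$, the edges assigned to $u$, and the reducts computed for the children. The components of $G'-\beta_u$ have at most $s$ vertices and fewer than $k$ neighbours each.

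For $j=k-1,\dots,0$, do the following. Sort the components with exactly $j$ neighbours by neighbourhood. For each neighbourhood $Y$, gather its components one at a time into a piece with boundary $Y$, minimising after each addition. The components that result have their neighbourhoods inside $Y$. So at the end, for every $Y\subseteq\beta_u$, the components with neighbourhood exactly $Y$ have at most $s$ vertices in total. Note that $G'$ is a faithful reduct of $(G_u,\beta_u)$, and hence of $(G_u,X_u)$.

We prove that $(G',X_u)$ is $(q,k)$-unbreakable. Let $(A,B)$ be a separation of order less than $k$ with $X_u\subseteq A$. Suppose that $A$ and $B$ each contain $k$ vertices of $\beta_u$. These two $k$-sets are joined by $k$ disjoint paths in $G^+$. By linkage-faithfulness, this remains true when $G_u$ is replaced by $G'$. The rest of $G^+$ meets $G'$ only in $X_u\subseteq A$, so all $k$ paths meet $A\cap B$, a contradiction.

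Thus one side, say $A$, has fewer than $k$ vertices in $\beta_u$; the count for $B$ is the same. A component of $G'-\beta_u$ which meets $A$ either meets $A\cap B$, or has its neighbourhood in $A\cap\beta_u$. Hence $|A|\le k+ks+2^ks=q$.

Apply the assumed algorithm to $(G',X_u)$ and minimise the result. The time spent at $u$ is linear in $|\beta_u|$ plus the numbers of assigned edges and of children. The decomposition was computed in linear time, so these quantities add up to $O(n+m)$.
\end{proof}

\subsection{Linkages}\label{ssec:linkages}

The next lemma is an algorithmic form of the clique minor argument of Robertson and Seymour~\cite{GM13}, which is also central in~\cite{KPS}.

\begin{lemma}\label{lem:clique}
Fix $x$ and $t>x^2+2x$. Given $G$, a set $X$ of at most $x$ vertices, and a $K_t$-model, one can compute in linear time:
\begin{itemize}
\item a separation $(A,B)$ of order at most $|X|$ with $X\subseteq A$ and $|B\setminus A|\ge t-x-x^2$;
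\item disjoint, connected, pairwise adjacent sets $D_y\subseteq B\setminus A$, for $y\in A\cap B$, such that $y$ has a neighbour in $D_y$.
\end{itemize}
\end{lemma}
\begin{proof}
Discard the branch sets which meet $X$, and proceed in rounds. In round $i$, let $G_i$ be $G$ with each remaining branch set contracted, and let $K_i$ be the clique formed by the contracted vertices. For $R\subseteq V(G_i)\setminus K_i$, put $\partial_iR=(X\cup N_{G_i}(R))\setminus R$.

By Menger's theorem, the minimum $f_i\le|X|$ of $|\partial_iR|$ is the maximum number of disjoint $X$-$K_i$ paths. Boundedly many searches for augmenting paths give such paths, and an inclusion-minimal set $R_i$ attaining the minimum. Each path meets $S_i=\partial_iR_i$ exactly once. Let $Q_y$ be its part from $y\in S_i$ onwards; it avoids $R_i$.

If $S_i\cap K_i=\emptyset$, we stop. We return $A=R_i\cup S_i$ and $B=V(G)\setminus R_i$, and take for $D_y$ the set $Q_y-y$ with its last vertex expanded. All remaining branch sets lie in $B\setminus A$. Otherwise, we discard the branch sets in $S_i\cap K_i$ and start the next round.

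It remains to show that at most $x^2$ branch sets are discarded in these rounds. By induction on the rounds, we may assume below that more than $x$ branch sets remain.

We first prove that $f_i\le f_{i+1}$, and that $R_i\subseteq R_{i+1}$ in case of equality. Turn the paths $Q_y$ into disjoint connected sets $Q'_y$ of $G_{i+1}-R_i$ meeting $K_{i+1}$. If $y\notin K_i$, keep $Q_y$. Otherwise, take the branch set of $y$ together with a vertex of $K_{i+1}$ not used so far.

Let $R=R_i\cap R_{i+1}$ and $y\in\partial_iR$. If $y\in R_i$, then $y\in S_{i+1}$. Otherwise $y\in S_i$, and $Q'_y$ contains a vertex of $R_{i+1}\cup S_{i+1}$. As $Q'_y$ is connected and meets $K_{i+1}$, it meets $S_{i+1}\setminus R_i$. This defines an injection from $\partial_iR$ to $S_{i+1}$. Thus $f_i\le|\partial_iR|\le f_{i+1}$, and equality gives $R=R_i$ by minimality.

Now consider rounds $j<i$ with $f_j=f_i$. A branch set discarded in round $j$ has a neighbour in $R_j\subseteq R_i$. It also has a neighbour in $K_i\setminus S_i$. Being connected, it meets $S_i$. The sets discarded in round $i$ are themselves elements of $S_i$. So at most $f$ sets are discarded in all the rounds with value $f$, and at most $1+\dots+x\le x^2$ overall.
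\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kernel} for $d=0$]
All lists are empty, and faithful means linkage-faithful. Take $k=b+1$. By Lemma~\ref{lem:unbreakable}, we may assume that $(G,X)$ is $(q,k)$-unbreakable. Apply Proposition~\ref{prop:shrink} with $2k$ in place of $d$, and with $t=q+k^2+2k+1$. If it returns a reduct, we are done by Proposition~\ref{prop:basic}(3).

Otherwise apply Lemma~\ref{lem:clique} with $x=k$. Since $|B|>q$, we have $|A|\le q$. Contract each $D_y$ to a vertex and delete the rest of $B\setminus A$. This reduct has order at most $q+k$. To see that it is linkage-faithful, take a linkage with ends in $X$, and consider its maximal non-trivial subpaths all of whose edges meet $B\setminus A$. They are disjoint, and each joins two distinct vertices $y,y'\in A\cap B$. Replace each of them by the path $yD_yD_{y'}y'$.
\end{proof}

This also settles the case where few vertices have non-empty lists.

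\begin{lemma}\label{lem:twins}
Fix $d$. Given a $d$-labelled $(G,X)$ and a set $Z\supseteq X$ of bounded size outside of which all lists are empty, one can compute a faithful reduct of bounded order in linear time.
\end{lemma}
\begin{proof}
Replace each $v\in Z$ by $d+2$ \emph{twins} with empty lists, each adjacent to the neighbours of $v$ outside $Z$. Take the twins as boundary, and compute a linkage-faithful reduct by the case $d=0$. Merge the twins back, and restore their lists and the edges inside $Z$. This gives a reduct $G'$ of $(G,X)$ of bounded order.

Consider a subdivision in $G\cup F$, or a linkage with ends in $X$. Its edges in $G$ which do not lie inside $Z$ form internally disjoint paths with ends in $Z$ and interiors outside $Z$. At most $d+2$ of them end at any vertex. So they give a linkage between twins, to which we add the unused twins as one-vertex paths. An equivalent linkage in the reduct provides the required paths in $G'$.
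\end{proof}

\subsection{Subdivisions}\label{ssec:subdivisions}

It remains to find a bounded set of candidates for the branch vertices. As in~\cite{GKMW}, we distinguish whether many vertices of large degree are available.

\begin{lemma}\label{lem:candidates}
Fix $d$, $q'$ and $t>q'+d+2d^2+d^4$. Let $J$ be a $d$-labelled graph with a $K_t$ minor, in which every separation of order at most $d^2+d$ has a side with at most $q'$ vertices. Let $Y_0$ be a given set of bounded size outside of which all non-empty lists are equal. One can compute in linear time a set $Z$ of bounded size such that, for every $d$-pattern $H$, if $J$ has an $H$-subdivision then it has one with all its branch vertices in $Z$.
\end{lemma}
\begin{proof}
Put $\lambda=q'+d^2+d$. Call a vertex \emph{heavy} if its degree is at least $\lambda$, and \emph{light} otherwise.

A \emph{sketch} of $H$ consists of distinct branch vertices $\varphi(i)$ respecting the lists and, for each ordered pair $(i,j)$ with $ij\in E(H)$, a path $R_{ij}$ starting at $\varphi(i)$. This path has at most $\lambda$ edges, and only its last vertex may be heavy. We require:
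\begin{enumerate}
\item[(S1)] each edge $ij$ is \emph{closed}, meaning that $R_{ij}$ has only light vertices, ends at $\varphi(j)$, and is the reversal of $R_{ji}$; or \emph{open}, meaning that each of $R_{ij}$ and $R_{ji}$ ends at a heavy vertex or has exactly $\lambda$ edges;
\item[(S2)] $R_{ij}$ contains no branch vertex other than $\varphi(i)$ and $\varphi(j)$, and paths belonging to distinct edges of $H$ share only branch vertices.
\end{enumerate}
A sketch has at most $\nu=d+d^2\lambda$ vertices.

\begin{claim}\label{claim:sketch}
$J$ has an $H$-subdivision with given branch vertices if and only if it has a sketch of $H$ with these branch vertices.
\end{claim}
\noindent\emph{Proof.}
From a subdivision we get a sketch by following each path from each of its ends, and stopping at the first heavy vertex, after $\lambda$ edges, or at the other end.

Conversely, take a sketch, and let $\Phi$ be its set of branch vertices. Edges $ij$ with $\varphi(i)\varphi(j)\in E(J)$ are realised directly, and we ignore them. For each remaining ordered pair $(i,j)$, add to $J-\Phi$ a vertex $x_{ij}$ adjacent to the neighbours of $\varphi(i)$ outside $\Phi$. Call this graph $\hat J$, and let $T$ be the set of the at most $d^2$ new vertices. We need a linkage of $\hat J$ joining each $x_{ij}$ to $x_{ji}$.

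If $R_{ij}\cup R_{ji}$ is connected, it yields a \emph{full} path from $x_{ij}$ to $x_{ji}$. Otherwise $ij$ is open, and we get two \emph{partial} paths starting at $x_{ij}$ and $x_{ji}$. By (S2), all these paths are disjoint.

Apply Lemma~\ref{lem:clique} to $\hat J$, $T$ and $t-d$ branch sets which avoid $\Phi$. The pair $((A\setminus T)\cup\Phi,(B\setminus T)\cup\Phi)$ is a separation of $J$ of order at most $d^2+d$, and its second side has more than $q'$ vertices. Hence $|A|\le q'+d^2=\lambda-d$, and the vertices of $A\setminus B$ have degree less than $\lambda-d$ in $\hat J$. A partial path has $\lambda$ edges, or ends at a vertex of degree at least $\lambda-d$ in $\hat J$. So it meets $A\cap B$, and we cut it at its first vertex there.

Keep the full paths which lie in $A$. Of any other full path, keep the two disjoint segments from its ends to $A\cap B$. Each unfinished pair now has two paths in $A$ ending at distinct vertices $y,y'\in A\cap B$. We join them through $D_y\cup D_{y'}$.\hfill$\lhd$

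\medskip
It thus suffices to move the branch vertices of a sketch into $Z$.

\step{1. At least $\nu+d$ heavy vertices outside $Y_0$ have non-empty lists.}
Choose a set $Y$ of $\nu+d$ of them. Let $Z$ consist of $Y$ and of the last vertices of all paths which start in $Y_0$, have at most $d\lambda$ edges, and contain no heavy vertex before the last one. This set has bounded size.

Given a sketch, let $I$ be the least set which contains every $i$ with $\varphi(i)\in Y_0$, and contains $j$ whenever $i\in I$ and $\varphi(j)$ lies on $R_{ij}$. Then $\varphi(I)\subseteq Z$. Move the branch vertices of all $i\notin I$ to distinct vertices of $Y$ outside the sketch, which have the same list, and reduce their paths $R_{ij}$ to single vertices. If $i\in I$ and $j\notin I$, then the edge $ij$ was open and $R_{ij}$ avoided the old $\varphi(j)$. So (S1) and (S2) still hold.

\step{2. Otherwise.}
Now the set $Y$ of all heavy vertices with non-empty lists has bounded size. A \emph{germ} is a tuple of at most $\nu$ distinct vertices whose light members induce a non-empty connected graph, and whose heavy members are each adjacent to a light member. Light vertices have bounded degree, so all germs can be listed in linear time. Two germs $u,u'$ of the same length are \emph{similar} if $u_j\mapsto u'_j$ preserves lists, heaviness, and adjacency to light members, and fixes the members of $Y$. There are boundedly many similarity classes.

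In each class we \emph{keep} boundedly many germs, so that the following holds.
\begin{quote}
For every germ $u$ of the class and every set $W$ of at most $\nu$ vertices, some kept germ $u'$ satisfies, for all $j$, $u'_j=u_j$ or $u'_j\notin W$.
\end{quote}
This is a representative family in the sense of Monien~\cite{Mon}, computed by a search tree of depth $\nu^2$. Each node holds a set of forbidden pairs (position, vertex), empty at the root. It keeps one germ $u'$ of the class which contains no forbidden pair, if there is one. It then has one child for each position $j$, where $(j,u'_j)$ is forbidden in addition. Given $u$ and $W$, descend from the root by forbidding only pairs $(j,w)$ with $w\in W$ and $w\ne u_j$. The germ $u$ always remains available, and there are at most $\nu^2$ such pairs. So we reach a node whose germ is as required.

Let $Z$ consist of $Y$ and of the vertices of the kept germs. Given a sketch, call \emph{clusters} the components of the graph obtained from it by deleting its heavy vertices. A cluster, together with the heavy ends of the paths starting in it, forms a germ $u$. Take $u'$ as above, for $W$ the vertex set of the sketch. Replace the branch vertices in this cluster, and the paths starting at them, by their images under $u_j\mapsto u'_j$.

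Similarity preserves the lists and (S1). For (S2), consider the map which sends each $u'_j$ back to $u_j$ and fixes all other vertices. It sends the new paths onto the old ones. The only preimage of an old branch vertex in the new sketch is the corresponding new branch vertex: light vertices of the cluster lie on no other paths, and heavy branch vertices belong to $Y$ and are fixed. So (S2) is inherited.

The other clusters are unchanged. After treating each cluster once, all branch vertices lie in $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
Take $k>\max(b,2d^2+2d)$. By Lemma~\ref{lem:unbreakable}, we may assume that $(G,X)$ is $(q,k)$-unbreakable. Put $q'=q+2k+d+d^2$ and choose $t$ as in Lemma~\ref{lem:candidates}. Apply Proposition~\ref{prop:shrink} with $d+2k$ in place of $d$. If it returns a reduct we are done, so assume that $G$ has a $K_t$ minor.

Let $F$ be a small context, and let $(A,B)$ be a separation of $G\cup F$ of order at most $d^2+d<k/2$. The sets $X\setminus A$ and $X\setminus B$ are disjoint, so by symmetry $|X\setminus A|<k/2$. Then $((A\cap V(G))\cup X,\ B\cap V(G))$ is a separation of $G$ of order less than $k$. Hence $A$ or $B$ has at most $q+|V(F)|\le q'$ vertices. So Lemma~\ref{lem:candidates} applies to $J=G\cup F$ with $Y_0=V(F)$.

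Let $Z$ consist of $X$ and of the vertices of $G$ returned by that lemma, over the boundedly many small contexts. Empty all lists outside $Z$. This is linkage-faithful, and it is $d$-faithful by Lemma~\ref{lem:small}(1). Conclude with Lemma~\ref{lem:twins}.
\end{proof}

\subsection{Extracting solutions}\label{ssec:extract}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume $V(H)=[d]$, and let $X$ be the image of $\rho$. Give $\rho(i)$ the list $\{i\}$. Give each vertex of $M\setminus X$ the list of all $i$ on which $\rho$ is undefined, and all other vertices the empty list. The solutions are exactly the $H$-subdivisions, and $(G,X)$ is uniform.

Compute a faithful reduct $G'$ by Theorem~\ref{thm:kernel}. Using the edgeless context on $X$, we see that $G$ has an $H$-subdivision if and only if $G'$ has one. Search $G'$ exhaustively, and lift the result.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
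Take a rooted model of a fixed graph. Keep one edge between branch sets for each required adjacency and, in each branch set, a minimal non-empty tree joining its roots and the ends of these edges. The result is a rooted subdivision of one of boundedly many graphs, and each such subdivision gives back a model. So boundedly many calls to Theorem~\ref{thm:main} suffice. A minor-closed class has finitely many excluded minors~\cite{GM20}, and we test for each.

For $k$ edge-disjoint paths, or an immersion of a graph with $k$ edges, replace each vertex by $k+1$ copies. Replace each edge by a new vertex adjacent to all copies of its two ends. Edge-disjoint paths of $G$ correspond to internally disjoint paths of this graph. For the first problem, take as terminals of the $i$th path the $i$th copies of its given ends. For the second, let $M$ contain one copy of each vertex.
\end{proof}

\subsection{Complexity}

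Each algorithm above runs in time $f\cdot(n+m)$, where $f$ depends only on the fixed parameters. We have made no attempt to estimate $f$.

\begin{remark}
The function $f$ can be taken computable, with a single algorithm for all $H$. The constants of Theorems~\ref{thm:flat} and~\ref{thm:irr} are computable by~\cite{KK,KTW} and~\cite{KW}. For Theorem~\ref{thm:wqo} one uses the method of~\cite{AGK}. The minimal rooted graphs realising a given set of linkages have no irrelevant vertex, so their treewidth has a computable bound~\cite{GM13,KW}. They form a finite class definable in monadic second-order logic. On graphs of bounded treewidth it is decidable whether such a class has a member with more than $j$ vertices, and we try $j=1,2,\dots$ until it has none.
\end{remark}

\end{document}
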